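\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Int}{\operatorname{int}}

\title{Euclidean 3-space has a smooth foliation by circles,\\ but no analytic one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A circle foliation is an oriented foliation whose leaves are simple closed curves. Vogt proved that $\R^3$ admits one. We show that such a foliation can be of class $C^\infty$ and cannot be real analytic. The smooth example comes from a more general result on punctured 3-manifolds.
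\end{abstract}

\section{Introduction}

A \textbf{circle foliation} is the partition of a manifold into the orbits of a nowhere zero vector field, all of whose orbits are periodic. In 1972, Epstein proved that on a compact 3-manifold every circle foliation is a Seifert fibration \cite{Epstein}. The space $\R^3$ has no Seifert fibration, and the question whether it has a circle foliation is attributed to Epstein. In 1989, Vogt answered it by foliating $\R^3$ and some other punctured 3-manifolds by circles \cite{Vogt89}. He later studied Euclidean spaces of higher dimension \cite{Vogt93} and obstructions in dimension three \cite{Vogt94}. We consider the regularity of such foliations.

\begin{question}\label{question}
Does $\R^3$ have a circle foliation of class $C^\infty$? Does it have a real analytic one?
\end{question}

We know of no earlier answer to either part, and we settle both. The first answer is a special case of the following theorem.

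\begin{theorem}\label{smooth}
Let $M$ be a closed connected 3-manifold, orientable or not, with a Heegaard splitting of genus $g\geq1$. Then the complement of any $g$ points in $M$ has a $C^\infty$ circle foliation.
\end{theorem}

Every closed 3-manifold has a Heegaard splitting, so the theorem applies to all of them, including the hyperbolic ones. For $M=S^3$ and $g=1$, it gives:

\begin{corollary}
There is a nowhere zero $C^\infty$ vector field on $\R^3$ whose orbits are all periodic.
\end{corollary}

The answer to the second part of Question \ref{question} is negative.

\begin{theorem}\label{analytic}
Every nowhere zero real analytic vector field on $\R^3$ has an orbit that is not periodic. Hence $\R^3$ has no real analytic foliation by circles.
\end{theorem}

The proof of Theorem \ref{smooth} follows the scheme of Vejnar's broom that is not a fan \cite{Vejnar}. There, a family of arcs misses some small pieces of a continuum. Each of these pieces is covered by gluing in a new copy of a fixed block, which leaves smaller pieces uncovered, and these defects shrink to one point. Here the block is a foliated solid torus, it is glued in along an annulus, and the defects are handles that shrink to a puncture. The main difficulty is to keep the gluing smooth, because the old leaves cross the gluing annulus in both directions. We remove it by a zigzag change of coordinates, similar in spirit to the wrinkles of \cite{EM}, followed by a spinning of the kind introduced by Reeb \cite{Reeb}.

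The existence of circle foliations on $\R^3$ is due to Vogt. We use no result of \cite{Vogt89} and have not compared the two constructions in detail. Whatever they have in common should be credited to him. The proof of Theorem \ref{analytic} adapts Epstein's hierarchy of bad sets \cite{Epstein}, a lemma of Weaver \cite{Weaver}, and the use of closed forms in \cite{EMS}. See \cite{Vogt02} for an account of these methods.

\section{Preliminaries}

Smooth means $C^\infty$, and $S^1=\R/\mathbb Z$. We write $X$ for any positively oriented vector field tangent to the foliation under discussion. Collars, regular neighborhoods and rounding of corners are used in the standard way (see \cite{Hirsch}).

Let $N$ be a compact 3-manifold, possibly disconnected, with boundary $S$ and interior $N^\circ$. We write a collar of $S$ as $S\times[0,\infty]$, with last coordinate $s$. The boundary is $s=\infty$, and $u=e^{-s}$ is a smooth coordinate up to the boundary.

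\begin{definition}
A smooth circle foliation of $N^\circ$ is \textbf{outgoing} if there are a collar, a number $s_0$ and a compact set $K\subseteq S$ such that
\begin{itemize}
\item $S\setminus K$ is a union of finitely many disjoint open discs,
\item $Xs>0$ on $K\times[s_0,\infty)$.
\end{itemize}
\end{definition}

We will replace foliations by their images under diffeomorphisms of $N^\circ$, which need not extend to the boundary. Such a diffeomorphism is \emph{level preserving} if it is supported in the collar and preserves $s$. It then preserves the function $Xs$.

For compact 3-dimensional submanifolds $N\subseteq N'$ of $M$, we write $N\prec N'$ if the following holds. For every outgoing foliation $\F$ of $N^\circ$ and every compact $E\subseteq N^\circ$, there are an outgoing foliation $\F'$ of $N'^\circ$ and a smooth embedding $j:N^\circ\to N'^\circ$ that is the identity on $E$ and maps oriented leaves of $\F$ onto oriented leaves of $\F'$. This relation is transitive. Moreover, $N\prec N'$ implies $N\prec f(N')$ for every diffeomorphism $f$ of $M$ that fixes $N$ pointwise.

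A \emph{tube} is a disc bundle over the circle, i.e., a solid torus or a solid Klein bottle. A \emph{bridge} on $N\subseteq M$ is a copy of $(S^1\times[-1,1])\times[-1,1]$ in $M$ that meets $N$ exactly in the two annuli $(S^1\times[-1,1])\times\{\pm1\}\subseteq\partial N$.

We need the following two classical facts in Section \ref{secanalytic}.

\begin{lemma}[see \cite{BM}]\label{curves}
Near any of its points $x$, a proper real analytic subset of a disc consists of $x$ and finitely many disjoint regular analytic open arcs that end at $x$.
\end{lemma}

\begin{lemma}[see \cite{BuMu}]\label{twofibres}
A compact submanifold of $S^3$ that is Seifert fibred over a disc has at most two exceptional fibres.
\end{lemma}

\section{Proof of Theorem \ref{smooth}}

We first foliate the tubes. Then we prove the following proposition, and finally we apply it infinitely many times.

\begin{proposition}\label{bridge}
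If $N'$ is a regular neighborhood of the union of $N$ and finitely many disjoint bridges on $N$, then $N\prec N'$.
\end{proposition}

\subsubsection*{The interior of a tube has an outgoing foliation}

A tube $V$ is the mapping torus of the identity or of a reflection of the disc. Its suspension flow $\varphi_t$ is periodic, and we normalize it so that $\varphi_1$ is the identity. Choose an invariant collar. Cover a meridian of $S=\partial V$ by two open arcs, push one of them slightly along the flow, and thicken both. We get two disjoint open discs whose union meets every orbit in $S$. Let $K$ be their complement.

Take a smooth $f\geq0$ supported in the discs, with positive mean on every orbit in $S$. Dividing by this mean, we may assume that it equals 1. The function
\[w(x)=\int_0^1t\,\bigl(1-f(\varphi_tx)\bigr)\,dt\]
satisfies $Xw=1-f$, so $Xw=1$ on $K$. Apply a diffeomorphism of $V^\circ$ given by $(x,s)\mapsto(x,s+w(x))$ for large $s$. The image of the foliation is outgoing. In particular, $N\prec N\cup V$ for every tube $V$ disjoint from $N$.

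\subsubsection*{Enlarging the set $K$}

We begin the proof of Proposition \ref{bridge}. Fix an outgoing foliation of $N^\circ$ and a compact $E\subseteq N^\circ$. Every diffeomorphism below can be supported where $s$ is as large as we wish, and so it can be taken to fix $E$. We increase $s_0$ whenever needed.

Extend the attaching annuli of the bridges to disjoint annuli $S^1\times[-3,3]\subseteq S$, with coordinates $(\theta,r)$. We arrange that $K$ contains all of them.

Choose a point $p_i$ in each disc of $S\setminus K$. After a level preserving diffeomorphism given by an isotopy of $S$, the points $p_i$ lie outside the annuli. Let $K_1$ be the complement of small open discs around the $p_i$, so that $K_1$ contains the annuli.

Identify each disc of $S\setminus K$ with $\R^2$, with $p_i$ as the origin. Multiply the outward radial field by a positive function that decays so fast that the extension by zero is smooth on $S$. For the resulting flow $f_t$, the sets $f_t(K_1)$ eventually lie in any neighborhood of $K$. The condition $Xs>0$ is open. Hence, if a smooth function $t(s)$ grows fast enough, then $Xs>0$ on $f_{t(s)}(K_1)\times\{s\}$ for all large $s$. Take $t(s)=0$ for small $s$, pull the foliation back by $(x,s)\mapsto(f_{t(s)}x,s)$, and replace $K$ by $K_1$.

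\subsubsection*{The zigzag}

Let $Q=S^1\times[-3,3]$ be one of the annuli. We find a level preserving diffeomorphism, supported over $Q$, after which the foliation is spanned by
\begin{equation}\label{invariant}
\partial_s+b(r,s)\,\partial_r\qquad\text{for $|r|\leq2$ and large $s$.}
\end{equation}
The point is that $b$ does not depend on $\theta$.

Normalize $X$ so that $Xs=1$ on $Q\times[s_0,\infty)$, and let $\varphi_t$ be its local flow. For a smooth function $\sigma(r,s)$ that vanishes when $|r|\geq2$ or $s\leq s_0+1$, put
\[\Phi(\theta,r,s)=\varphi_{\sigma(r,s)}\bigl(\theta,\,r,\,s-\sigma(r,s)\bigr).\]
This map preserves $s$. There is a positive continuous function $\varepsilon(s)$ such that the bounds $|\sigma|,|\partial_r\sigma|\leq\varepsilon(s)$ make $\Phi$ a diffeomorphism. Indeed, on each level $\Phi$ is then $C^1$-close to the identity and equal to it near $\partial Q$. No bound on $\partial_s\sigma$ is needed. Furthermore, $\Phi_*\partial_s=X$ wherever $\partial_s\sigma=1$.

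Choose $s_0+1<s_1<s_2<\dots$ tending to infinity, with gaps $d_k=s_{k+1}-s_k$. Let $c(s)\in[-1,1]$ be smooth with $c(s_k)=(-1)^k$. Fix a smooth $\psi:\R\to[0,1]$ that equals 0 on $(-\infty,-1/2]$ and 1 on $[1/2,\infty)$, and put
\[\tau_k(r)=s_k+d_k\,\psi\bigl((-1)^{k+1}r\bigr).\]
Then $\tau_{k-1}(r)=\tau_k(r)=s_k$ whenever $|r-(-1)^k|\leq1/2$.

Define $\tau(r,s)=\tau_k(r)$ for $s\in[s_k,s_{k+1}]$, except on short intervals around the points $s_k$, $k\geq2$, on which $|c(s)-(-1)^k|<1/4$. On these intervals, pass smoothly from $\tau_{k-1}$ to $\tau_k$ by convex combinations with coefficients depending on $s$. Then $\partial_s\tau=0$ near the graph $r=c(s)$. Both $s-\tau$ and $\partial_r\tau$ are bounded by a fixed multiple of the adjacent gaps.

Let $\sigma$ be $s-\tau$ multiplied by fixed cutoff functions, which equal 1 for $|r|\leq3/2$ and $s\geq s_1+1$, and make the product vanish for $|r|\geq2$ and for $s$ near or below $s_1$. If the gaps are small enough, then $\Phi$ is a diffeomorphism. After pulling back by $\Phi$, we have $X=\partial_s$ on a strip $|r-c(s)|\leq\delta(s)$ for large $s$, where $\delta$ is smooth and positive.

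Finally, pull back by $(\theta,r,s)\mapsto(\theta,g_s(r),s)$. Here $g_s$ is a smooth family of diffeomorphisms of $[-3,3]$, equal to the identity near $\pm3$ and for small $s$, that maps $[-2,2]$ into the strip for large $s$. This gives \eqref{invariant}.

\subsubsection*{The spinning}

For every positive continuous function $\varepsilon(s)$, there is a positive smooth function $a(s)$ with $|a^{(i)}(s)|\leq\varepsilon(s)$ whenever $s\geq i$. It suffices to add translates of a bump function with small coefficients. As $\partial_u=-e^s\partial_s$, we can therefore choose $a$ so that $au$ and $ab$, with all their derivatives in $(r,u)$, tend to zero as $u\to0$, uniformly for $|r|\leq2$.

Take a function $G$ that vanishes for small $s$ and satisfies $G'=1/a$ for large $s$. Take a cutoff $\chi(r)$ equal to 1 on $[-2,2]$ and to 0 near $\pm3$. Apply the level preserving diffeomorphism
\[(\theta,r,s)\mapsto(\theta+\chi(r)G(s),\,r,\,s).\]
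For $|r|\leq2$ and small $u$, the new foliation is spanned by
\begin{equation}\label{flat}
X=\partial_\theta+ab\,\partial_r-au\,\partial_u.
\end{equation}
This field extends smoothly to $u=0$, where it agrees with $\partial_\theta$ to infinite order. We do this over all the annuli. The inequality $Xs>0$ still holds on $K\times[s_0,\infty)$.

\subsubsection*{The manifold $Y$}

We describe the gluing for one bridge, since disjoint bridges do not interact. Let $Q_+$ and $Q_-$ be its two annuli, with coordinates matched by the bridge. Put $t=u$ over $Q_+$ and $t=-u$ over $Q_-$. Form $Y$ by adding to $N^\circ$ the open annulus
\[\{(\theta,r,t):|r|<1,\ t=0\},\]
and use $(\theta,r,t)$ as a chart around it. By \eqref{flat}, the foliation extends smoothly to $Y$. The old leaves are unchanged, and the new ones are the circles $r=\text{const}$, $t=0$.

Choose a smooth $\rho(r)$ that vanishes for $|r|\geq1$, is positive for $|r|<1$, and has $r\rho'(r)<0$ for $0<|r|<1$. Put
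\[u'=\sqrt{t^2+\rho(r)^2}\]
in the chart, and $u'=u$ in the rest of the collar. For small $\varepsilon$, the function $u'$ is a proper submersion of $\{0<u'\leq\varepsilon\}$ onto $(0,\varepsilon]$. Its gradient, for a metric that is Euclidean in the chart and a product along the collar, identifies this set with $S'\times(0,\varepsilon]$, where $S'=\{u'=\varepsilon\}$. The gradient lines preserve $\theta$, and outside $|r|<1$ they are the old collar lines.

Thus $Y$ is the interior of a compact manifold with collar coordinate $s'=-\log u'$. The set $\{u'\geq\varepsilon\}$ is a slightly shrunk copy of $N$ with the bridge attached and the corners rounded. Hence the compact manifold is diffeomorphic to $N'$, by a diffeomorphism that is the identity on $E$.

\subsubsection*{The foliation of $Y$ can be made outgoing}

The part of $S'$ given by $|r|<2$ consists of two open annuli, one with $r>0$ and one with $r<0$. Let $K'$ consist of the part of $K$ outside $|r|<2$, together with the arc $\theta=0$ across each of these two annuli. Then $S'\setminus K'$ consists of the old discs and two open rectangles.

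Where $|r|\geq1$, we have $s'=s$. So the inequality $Xs'>0$ over $K'$ can fail only over the middle parts of the two arcs. Over the two annuli we have $X\theta=1$ for large $s'$, by \eqref{flat}.

On each annulus, take a compactly supported function $\chi\geq0$ that equals 1 where $|r|\leq1$. Take a locally finite partition of unity $(\lambda_k)$ with compact supports, whose sum is 1 for large $s'$ and 0 for small $s'$. Put
\[s''=s'+\chi\sum_k\lambda_k(s')\frac{c_k}{n_k}\sin(2\pi n_k\theta).\]
Here $c_k>0$ exceeds $|Xs'|$ on the relevant compact part of the strip $\theta=0$. The integers $n_k$ are so large that the added term and its $s'$-derivative are less than $1/2$ in absolute value.

Replacing $s'$ by $s''$ defines a diffeomorphism of $Y$ that fixes $K'\times[s_0,\infty)$ pointwise. At $\theta=0$ we have
\[Xs''=Xs'+2\pi\chi\sum_k\lambda_kc_k>0\]
for large $s'$. So the image of the foliation is outgoing. Let $j$ be the composition of all the diffeomorphisms and inclusions above. This proves Proposition \ref{bridge}.

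\subsubsection*{The manifolds $N_n$}

Write $M$ as the union of two handlebodies of genus $g$. The first one consists of $g$ disjoint tubes joined by $g-1$ one-handles. Replace each of these handles $D^2\times[-1,1]$ by the bridge obtained by removing a thinner concentric cylinder. Let $N_1$ be a thin regular neighborhood of the tubes and bridges. Then $N_1^\circ$ has an outgoing foliation, and $M\setminus N_1^\circ$ consists of $g-1$ balls and a handlebody $C_1$ of genus $g$.

Suppose that $M\setminus N_n^\circ$ consists of $g-1$ balls and a handlebody $C_n$ of genus $g$. Write $C_n$ as a ball $P$ with $g$ one-handles. Join the two ends of the core of each handle by an arc in $P$, so that the $g$ arcs form a trivial tangle. Let $V_1,\dots,V_g$ be thin tubes around the resulting closed curves. The part of the $i$-th handle outside $V_i^\circ$ is a bridge between $N_n$ and $V_i$.

Let $N_{n+1}$ be a regular neighborhood of the union of $N_n$, these tubes and these bridges. By Proposition \ref{bridge},
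\[N_n\prec N_n\cup V_1\cup\dots\cup V_g\prec N_{n+1}.\]
The old handles are now covered. What remains of $C_n$ is a ball with a neighborhood of a trivial tangle removed. This is again a handlebody $C_{n+1}$ of genus $g$, and it lies in a ball inside $C_n^\circ$.

So every component of $M\setminus N_{n+1}^\circ$ lies in a ball disjoint from $N_n$. After a diffeomorphism of $M$ that fixes $N_n$, all these components have diameter less than $1/n$. Consequently, $\bigcup_nN_n^\circ$ is the complement of $g$ points. Any two $g$-point subsets of $M$ differ by a diffeomorphism, so it remains to foliate this union.

\subsubsection*{The limit foliation}

For each $k$, fix compact sets $K_{k,1}\subseteq K_{k,2}\subseteq\cdots$ whose interiors cover $N_k^\circ$. We choose outgoing foliations $\F_n$ of $N_n^\circ$ and embeddings $j_n:N_n^\circ\to N_{n+1}^\circ$ inductively, using $N_n\prec N_{n+1}$ with
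\[E_n=\bigcup_{k\leq n}\bigl(K_{k,n}\cup j_{k,n}(K_{k,n})\bigr).\]
Here $j_{k,n}=j_{n-1}\circ\dots\circ j_k$, and $j_{n,n}$ is the identity.

Every point $x$ of $\bigcup_nN_n^\circ$ has a neighborhood contained in $E_n$ for all $n$ from some $k$ on. The foliations $\F_n$, $n\geq k$, agree on this neighborhood. Hence they define a smooth oriented foliation $\F$ of the union.

Let $L$ be the leaf of $\F_k$ through $x$, and choose $m\geq k$ with $L\subseteq K_{k,m}$. The circle $L'=j_{k,m}(L)$ contains $x$. By induction, $L'=j_{k,n}(L)\subseteq E_n$ for all $n\geq m$. So $L'$ is a leaf of all these $\F_n$, and therefore it is the leaf of $\F$ through $x$. This proves Theorem \ref{smooth}. \qed

\section{Proof of Theorem \ref{analytic}}\label{secanalytic}

Suppose that $X$ is a nowhere zero analytic vector field on $\R^3$ whose orbits are all periodic. This also covers the second sentence of the theorem, since a 1-dimensional analytic foliation of $\R^3$ has an analytic unit tangent field.

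\subsubsection*{Notation}

A set is \emph{saturated} if it is a union of leaves. Let $p(x)$ be the least period of $x$. This function is lower semicontinuous. Put $B_0=\R^3$, let $B_{\alpha+1}$ be the set of points of $B_\alpha$ at which $p|B_\alpha$ is not locally bounded, and take intersections at limit ordinals. These sets are closed and saturated. By the Baire theorem, $B_{\alpha+1}$ is nowhere dense in $B_\alpha$, so the sets are eventually empty. Write $B=B_1$. Leaves in $B$ are \emph{bad}, and the others are \emph{good}.

For a leaf $\beta$, let $h$ be the return map of an analytic transverse disc $D$ centered at $0\in\beta$. It is analytic and preserves orientation. If $Dh(0)$ has an eigenvalue that is a root of unity, let $m(\beta)$ be its order. Otherwise, let $m(\beta)=1$. Since the determinant is positive, this is well defined. When there is such an eigenvalue, both eigenvalues of $Dh(0)^{m(\beta)}$ are positive.

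\subsubsection*{Leaves near a given leaf}

\begin{lemma}\label{local}
Let $\beta$ be a leaf and $m=m(\beta)$.
\begin{enumerate}
\item[(a)] Let $L_j\neq\beta$ be leaves with bounded periods through points converging to a point of $\beta$. For large $j$, the leaf $L_j$ lies in a prescribed tubular neighborhood of $\beta$, winds $m$ times around it, and has $m(L_j)=1$.
\item[(b)] If $\beta$ is good, then $h^m$ is the identity near $0$. If $\beta$ is bad, then the fixed points of $h^m$ near $0$ form a proper analytic subset, and the leaves through them are bad.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), we may assume that $L_j$ meets $D$ in a point $x_j\to0$ whose least $h$-period is a fixed number $k$. Then $Dh(0)^k$ has the eigenvalue 1, so $k=qm$ for some $q$. Put $f=h^m$ and $v_j=f(x_j)-x_j$. Then
\[0=f^q(x_j)-x_j=\Bigl(\sum_{i<q}Df(0)^i+o(1)\Bigr)v_j.\]
The sum is invertible, so $v_j=0$ for large $j$, and $k=m$. By Lemma \ref{curves}, $x_j$ is not an isolated fixed point of $f$ for large $j$. Hence $Df(x_j)$ has the eigenvalue 1, and $m(L_j)=1$.

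The first claim of (b) follows from (a). If $h^m$ is the identity near 0, then $\beta$ is clearly good. If a good leaf passes through a fixed point $y\neq0$ of $h^m$ near 0, then $h^m$ is the identity near $y$ by the first claim. By analyticity, it is then the identity near 0.
\end{proof}

It follows that the foliation is a Seifert fibration on $\R^3\setminus B$. Also, near a leaf $\beta\subseteq B\setminus B_2$, the set $B$ consists of $\beta$ and finitely many annuli of leaves that end on $\beta$.

\subsubsection*{Generic leaves}

Call a bad leaf \emph{generic} if, in some analytic coordinates on $D$,
\[h(r,u)=(r,u)+u^kv(r,u),\qquad k\geq1,\quad v(0,0)\neq0.\]
Along an arc of fixed points from Lemma \ref{local}(b), we can factor out the largest power of a defining function of the arc. So all leaves through the arc are generic, except for a discrete set of them.

\begin{lemma}\label{chart}
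A generic leaf $\beta$ has arbitrarily small smooth charts $S^1\times[-1,1]^2$, with coordinates $(\theta,r,u)$, such that
\begin{itemize}
\item the circles $r=\mathrm{const}$, $u=0$ are bad leaves, and $\beta$ is the one with $r=0$,
\item $Xr\neq0$ wherever $u\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
After adding a multiple of $u$ to $r$, the first component of $v(0,0)$ is nonzero. Then $r\circ h-r$ has a constant nonzero sign on each side of $u=0$, and $h$ preserves both sides. Rescale time near $\beta$ so that the flow satisfies $\varphi_1=h$ on $D$. Take a smooth compactly supported $\rho\geq0$ that has integral 1 and is positive on $[0,1]$. For $x\in D$ put
\[\tilde r(\varphi_tx)=\sum_{i\in\mathbb Z}r(h^ix)\int_{i-t}^{i+1-t}\rho.\]
This is a well defined smooth function near $\beta$. It equals $r(x)$ when $u(x)=0$, and its $t$-derivative is
\[\sum_i\rho(i-t)\bigl(r(h^ix)-r(h^{i-1}x)\bigr),\]
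which is nonzero when $u(x)\neq0$. Use $\tilde r$ as the new coordinate $r$, and a defining function of the annulus of leaves as $u$.
\end{proof}

\subsubsection*{Positive closed forms}

\begin{lemma}\label{form}
Let $Z\subseteq B$ be compact and saturated, with $p|Z$ bounded. There is a closed 1-form $\eta$ near $Z$ such that $\eta(X)>0$ and $m(L)\int_L\eta=1$ for all leaves $L\subseteq Z$.
\end{lemma}

\begin{proof}
By Lemma \ref{local}(a), a multiple of the angular form of a tubular neighborhood works for the leaves of $Z$ near any given leaf $\beta\subseteq Z$. These leaves lie on finitely many annuli ending on $\beta$. So $\beta$ has arbitrarily small compact saturated neighborhoods in $Z$ that are cut off by finitely many generic leaves.

By compactness, finitely many generic leaves cut $Z$ into parts, each of which has a form as required. In a chart at a cutting leaf, the two adjacent forms have the same period, so $\eta_2-\eta_1=df$. Join them by $\eta_1+d(\chi(r)f)$, where $\chi$ passes from 0 to 1. On $Z$ we have $Xr=0$, so the value of this form on $X$ is $(1-\chi)\eta_1(X)+\chi\eta_2(X)>0$.
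\end{proof}

\subsubsection*{The sets $B_\alpha$ have no compact open parts}

For $\alpha=1$, the next lemma is essentially Epstein's theorem. We also need it for $\alpha=2$.

\begin{lemma}\label{noncompact}
No $B_\alpha$ has a nonempty compact relatively open subset.
\end{lemma}

\begin{proof}
Such a subset is saturated. Intersecting it with the last $B_\delta$ that it meets, we get one on which $p$ is bounded. Let $\alpha$ be least such that $B_\alpha$ has a nonempty compact open subset $Z$ with $p|Z$ bounded. Clearly $\alpha\geq1$. Take $\eta$ from Lemma \ref{form} and a compact neighborhood $H$ of $Z$ with $\eta(X)>0$ on $H$ and $H\cap B_\alpha=Z$. For leaves $L\subseteq H$, put $e(L)=m(L)\int_L\eta$.

By compactness, there is $\gamma<\alpha$ with $B_{\gamma+1}\cap\partial H=\emptyset$. So $p|B_\gamma\leq p_0$ on a neighborhood of $\partial H$, for some $p_0$. On the other hand, $p|B_\gamma$ is unbounded near $Z$. Hence $\Int H$ contains a leaf of $B_\gamma$ whose value $c$ of $e$ exceeds both 1 and $p_0\max_H\eta(X)$.

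Let $P$ be the union of all leaves $L\subseteq B_\gamma\cap\Int H$ with $e(L)=c$. The function $p$ is bounded on $P$. Suppose that leaves $L_j\subseteq P$ accumulate on a different leaf $\beta$. By Lemma \ref{local}(a), eventually $m(L_j)=1$, so the period of $L_j$ exceeds $p_0$. Thus $\beta\subseteq\Int H$, and $e(\beta)=c$ by the same lemma. So $P$ is compact. It misses $Z$, where $e=1$.

Let $B_\delta$ be the last set of the hierarchy that meets $P$. Then $\gamma\leq\delta<\alpha$. Near $P\cap B_\delta$, the function $p|B_\delta$ is bounded, so Lemma \ref{local}(a) shows that $P\cap B_\delta$ is open in $B_\delta$. This contradicts the choice of $\alpha$.
\end{proof}

\subsubsection*{The components of $\R^3\setminus B$}

Let $U$ be such a component. It is Seifert fibred over a connected noncompact surface. A simple closed curve in this surface that avoids the exceptional points lifts to a torus, which bounds a compact saturated region in $\R^3$. By Lemma \ref{noncompact}, this region misses $B$, so it lies in $U$. Hence every such curve bounds a compact subsurface, and the surface is a plane. By Lemma \ref{twofibres}, it has at most two exceptional points.

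A \emph{core} of $U$ is the preimage $W$ of a closed disc that contains the exceptional points in its interior. Every compact subset of $U$ lies in the interior of a core. The set $U\setminus\Int W$ is a circle bundle over a half-open annulus, so its leaves are homologous to each other in it. Moreover, $U$ deformation retracts onto $W$, whose Euler characteristic is zero. In particular, $U\neq\R^3$, and so $B\neq\emptyset$.

\subsubsection*{The torus $\Theta$}

\begin{lemma}\label{torus}
Let $F$ be closed and saturated with $B_2\subseteq F\subseteq B$, and let $C$ be a continuum disjoint from $F$. There is a piecewise smooth torus $\Theta$, disjoint from $F$ and bounding a compact region $R$, such that
\begin{itemize}
\item $C\subseteq\Int R$ and $R\cap B_2=\emptyset$,
\item $\Theta\cap B$ is a finite union of generic leaves $\beta_i$, each essential in $\Theta$,
\item in a chart at $\beta_i$, we have $R=\{r\leq0\}$ and $B=\{u=0\}$.
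\end{itemize}
\end{lemma}

\begin{proof}
As in the proof of Lemma \ref{form}, the set $C\cap B$ has a compact saturated neighborhood $G$ in $B\setminus F$ that is cut off by finitely many generic leaves $\beta_i$. Choose small disjoint charts at these leaves, in which $B=\{u=0\}$ and $G=\{u=0,\ r\leq0\}$. Thicken $C\cup G$ to a compact set $H$ such that
\[C\subseteq\Int H,\qquad H\cap B=G,\qquad\partial H\cap B=\bigcup\beta_i,\]
and $H=\{r\leq0\}$ in the charts.

Outside the slices $\{r=0,\ |u|<1\}$, the set $\partial H$ is a compact subset of $\R^3\setminus B$. So $\partial H$ meets only finitely many components $U$. Choose cores $W_U$ of these components whose interiors cover that compact set.

Consider a half-slice $\Sigma=\{r=0,\ 0<\pm u\leq1\}$, lying in some $U$. By Lemma \ref{chart}, it is transverse to $X$. The projection of $\Sigma\setminus\Int W_U$ to the base of $U\setminus\Int W_U$ is a proper local diffeomorphism, hence a finite covering. Each component of $\Sigma\setminus\Int W_U$ is therefore a half-open annulus, and it must approach $u=0$. All points of $\Sigma$ with small $|u|$ lie in one component, so there is only one. Its boundary circle is transverse to the leaves in $\partial W_U$, so it is essential in $\partial W_U$.

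These circles cut each torus $\partial W_U$ that they meet into annuli. Hence the boundary of $H\cup\bigcup W_U$ consists of whole tori $\partial W_U$ and of closed surfaces glued from annuli. Each of these annuli either lies in some $\partial W_U$ or is a part of a slice with central circle $\beta_i$. A closed surface in $\R^3$ glued from annuli is a torus, and the annuli are essential in it.

Let $\Theta$ be the outer boundary of the component of $H\cup\bigcup W_U$ that contains $C$, and keep only the $\beta_i$ that lie in $\Theta$. As $\Theta$ misses $B_2$, Lemma \ref{noncompact} gives $R\cap B_2=\emptyset$. After shrinking the charts, all the conditions hold.
\end{proof}

The leaves $\beta_i$ are disjoint essential simple curves on a torus. Their classes in $H_1(\Theta)$ are thus nonzero and equal up to sign. Note also that $Z=B\cap R$ is compact and saturated, and $p|Z$ is bounded.

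\subsubsection*{The set $B_2$ is empty}

Suppose not. By Lemma \ref{noncompact}, $B_2$ has no isolated leaves. Near a leaf of $B_2\setminus B_3$, it lies on finitely many annuli, which contain only countably many leaves that are not generic. So there is a generic leaf $\beta\subseteq B_2\setminus B_3$. Choose a chart at $\beta$ in which $B_2$ is contained in the annulus $A=\{u=0\}$.

Bad leaves with unbounded periods accumulate on $\beta$, and they do not lie in $A$. We may assume that they accumulate from the side $u>0$, and that $Xr>0$ there. Let $C$ be the annulus $\{u=1\}$. Take a bump function $\phi\geq0$ supported in $(-1,1)$ with $\phi(0)>0$. Define $\omega_0=\phi(r)\,dr$ on the part $0<u<1$ of the chart, and $\omega_0=0$ elsewhere. This is a smooth closed form on $\R^3\setminus(A\cup C)$, and $\omega_0(X)\geq0$.

Apply Lemma \ref{torus} to $C$ and $F=A\cup B_2$. The torus $\Theta$ misses $A\cup C$, and $A$ lies outside $R$. The integrals $\int_{\beta_i}\omega_0$ are nonnegative and equal up to sign, so they have a common value $\kappa\geq0$. (Put $\kappa=0$ if there is no $\beta_i$.) Take $\eta$ from Lemma \ref{form} for $Z=B\cap R$.

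In a small chart at $\beta_i$, we have $\omega_0-\kappa\eta=df$ with $f$ bounded. Let $\chi(r)$ increase from 0 near $r=-1$ to 1 for $r\geq-1/2$. On each of the two sides $u>0$ and $u<0$, put $\omega=\kappa\eta+d(\chi f)$. Then
\[\omega(X)=(1-\chi)\kappa\,\eta(X)+\chi\,\omega_0(X)+f\chi'\,Xr.\]
The sign of $Xr$ is constant on each side. Adding a suitable constant to $f$ on each side separately, we get $\omega(X)\geq0$.

Extend $\omega$ by $\omega_0$ outside $R$, and by $\kappa\eta$ near the rest of $Z$. We obtain a closed form with $\omega(X)\geq0$, defined on the complement of $B\cup K$ for some compact $K\subseteq\R^3\setminus B$.

Take a bad leaf $\lambda$ through a point $x$ close to $\beta$ with $u(x)>0$. It lies outside $R$ and outside $B_2$, and $\int_\lambda\omega_0>0$. Since $B$ is nowhere dense and $p$ is lower semicontinuous, there are good leaves $L_j$ through points $x_j\to x$ with $p(x_j)\to\infty$. Only finitely many components of $\R^3\setminus B$ approach $x$, so we may assume that all $L_j$ lie in one component $U$.

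Let $W$ be a core of $U$ containing $K\cap U$. For large $j$, the leaves $L_j$ lie in $U\setminus W$ and are homologous there. So $\int_{L_j}\omega$ is eventually constant. However, $L_j$ follows $\lambda$ for more and more turns before it closes up. Near $\lambda$ we have $\omega=\omega_0$, and everywhere $\omega(X)\geq0$. Hence $\int_{L_j}\omega\to\infty$, a contradiction.

\subsubsection*{The final contradiction}

We now know that $B\neq\emptyset$ and $B_2=\emptyset$. Let $C$ be a ball containing a bad leaf $\beta$, and apply Lemma \ref{torus} with $F=\emptyset$. Put $R'=\R^3\setminus\Int R$. The sets $B\cap R$ and $B\cap R'$ are locally connected. By Lemma \ref{local}(a), the class $m(L)[L]$ is constant on each of their components, in the rational homology of $R$ and $R'$ respectively.

By Lemma \ref{noncompact}, the component of $B\cap R$ containing $\beta$ also contains some $\beta_i$. Since $\beta$ bounds in the ball $C$, the class of $\beta_i$ vanishes in $H_1(R;\mathbb Q)$.

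By the same lemma, some component of $B\cap R'$ that contains a leaf $\beta_j$ is unbounded. Otherwise the union of these components with $B\cap R$ would be compact and open in $B$. Fix a ball containing $R$. The bad leaves that meet this ball have bounded periods, so their union is bounded. Hence the unbounded component contains a leaf outside the ball, and this leaf bounds in $R'$. So the class of $\beta_j$ vanishes in $H_1(R';\mathbb Q)$.

Thus the nonzero class $[\beta_i]=\pm[\beta_j]$ lies in the kernel of
\[H_1(\Theta;\mathbb Q)\to H_1(R;\mathbb Q)\oplus H_1(R';\mathbb Q).\]
This map is injective by the Mayer--Vietoris sequence of $\R^3$. The contradiction proves Theorem \ref{analytic}. \qed

\section{Concluding remarks and questions}

\begin{remark}
The two proofs differ at Lemma \ref{chart}. In an analytic foliation, the leaves on one side of a generic bad leaf all drift in the same direction. In the smooth construction, the function $b$ in \eqref{invariant} is allowed to change sign infinitely often, and the flat factor in \eqref{flat} hides these oscillations.
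\end{remark}

\begin{question}
Is there a nowhere zero smooth divergence-free vector field on $\R^3$ whose orbits are all periodic?
\end{question}

\begin{remark}
In Theorem \ref{smooth}, one puncture is the limit of the defects. The other $g-1$ punctures come from the bridges in the first handlebody. We do not claim that this number is the least possible.
\end{remark}

\begin{question}
Is there a closed hyperbolic 3-manifold that has a circle foliation after removing one point?
\end{question}

\end{document}
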